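\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\e}{\mathsf e}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[]{Global stability of the selfsimilar dynamics\\ of a vortex filament}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Banica and Vega showed that small and regular perturbations of a selfsimilar solution of the binormal flow develop the same corner as the selfsimilar solution. We prove this for every square integrable perturbation of the filament function, with no smallness, regularity or weight, and also for a class of perturbations with slower decay. The frame of the curve is described uniformly on the whole line, with a rate whose exponent is optimal in $L^2$. Conversely, every curve with one corner and square integrable curvature is the trace of exactly one solution in our class. The main tool is a bound, uniform up to the singular time, for the difference of two solutions of the cubic Schr\"odinger equation. It comes from the Lax pair and allows arbitrary solitons.
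\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The binormal flow
\begin{equation}\label{BF}
\chi_t=\chi_x\land\chi_{xx}
\end{equation}
is the model of Da Rios \cite{DaR} for a vortex filament in an inviscid fluid. Here $\chi(t,\cdot)$ is a curve of $\R^3$ parametrized by arclength. We write $T=\chi_x$, and we denote by $N$ the complex normal vector of a parallel frame (see \S\ref{sframe}).

Up to rigid motions, the nontrivial selfsimilar solutions form a family $\chi_a$, $a>0$, with curvature $a/\sqrt t$ and torsion $x/2t$. Let $(T_a,N_a)$ be the frame of $\chi_a$, equal to the canonical basis at $x=0$. Guti\'errez, Rivas and Vega \cite{GRV} found vectors $A_a^\pm\in\mathbb S^2$ and $B_a^\pm\in\C^3$ such that
\begin{equation}\label{GRVest}
|T_a(t,x)-A_a^\pm|+\left|N_a(t,x)e^{-ia^2\log\frac{\sqrt t}{|x|}}-B_a^\pm\right|\leq C\frac{\sqrt t}{|x|},\qquad \pm x>0.
\end{equation}
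Thus a corner appears at $t=0$. Its angle $\theta$, measured between $A_a^+$ and $-A_a^-$, satisfies
\begin{equation}\label{angle}
\sin\frac\theta2=e^{-\pi\frac{a^2}2}.
\end{equation}

The transformation of Hasimoto \cite{Ha}, in the form given by Koiso \cite{Ko}, produces solutions of \eqref{BF} with curvature $|\psi|$ from solutions of
\begin{equation}\label{psi}
i\psi_t+\psi_{xx}+\frac12\left(|\psi|^2-\frac{a^2}t\right)\psi=0.
\end{equation}
The filament function of $\chi_a$ is $\psi_a=a\,t^{-1/2}e^{ix^2/4t}$. Following Banica and Vega we write a perturbation of it as
\begin{equation}\label{pc}
\psi=\psi_a+\phi,\qquad \phi(t,x)=\frac{e^{i\frac{x^2}{4t}}}{\sqrt t}\,\overline u\left(\frac1t,\frac xt\right).
\end{equation}
Then $u=u(\tau,y)$ solves
\begin{equation}\label{NLS}
iu_\tau+u_{yy}+\frac{a^2}{2\tau}(u+\overline u)+\frac1\tau\cN(u)=0,\qquad \cN(u)=\frac12\left(|u|^2u+au^2+2a|u|^2\right),
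\end{equation}
and the singular time $t=0$ becomes $\tau=\infty$. We set $u_1=u(1)$.

The stability of this dynamics was studied in \cite{BV1,BV2,BV3,BV4}. The main theorem of \cite{BV3} assumes that $u_1$ and four of its derivatives are small in the norm
$$\|f\|_{X^\gamma}=\|f\|_{L^2}+\||\xi|^{2\gamma}\hat f\|_{L^\infty(|\xi|\leq1)},\qquad \gamma<\tfrac14,$$
and that $yu_1$ and $yu_1'$ are in $L^2$. It states that $T(t,x)$ converges for $x\neq0$ at the rate $t^{\frac16^-}$, and that the limit curve has a corner with the angle \eqref{angle}. The weights were removed in \cite{BV4}. That paper also solves the initial value problem for $\mathcal C^4$ curves with a corner whose curvature is small in a weighted space. For small $a$ and more regular curves, Gu\'erin \cite{Gu} gave a shorter treatment of the initial value problem, with a rate $C(x)t^{1/4}$. See \cite{BV5,DMV} for recent surveys.

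All these results need smallness. The equation is focusing, its energy has no sign, and the conserved mass $\int(|a+u|^2-a^2)$ does not control $u$. The recent global theory for data without decay \cite{KWXZ} requires bounded derivatives, which $\psi_a$ does not have.

In this paper we remove both the smallness and the regularity assumptions. Let
$$m(\xi)=\min(1,|\xi|),\qquad \ell(\xi)=1-\log m(\xi),$$
and for $0\leq\sigma<\frac12$ define
$$L^2_\sigma=\{g:\ m^\sigma g\in L^2(\R)\},\qquad Z_\sigma=\{f:\ \hat f\in L^2_\sigma\},\qquad Z_*=\bigcup_{\sigma<1/2}Z_\sigma,$$
with $\hat f(\xi)=\int e^{-iy\xi}f(y)dy$. Thus $Z_0=L^2$ and $Z_\sigma=L^2+\dot H^\sigma$. Throughout the paper
$$\delta=\frac14-\frac\sigma2,\qquad \omega(t)=t^\delta\log\frac et.$$
The solutions of \eqref{BF} \emph{associated} with a solution $u$ of \eqref{NLS} are defined in \S\ref{sframe}. They differ from each other by rigid motions.

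\begin{theorem}\label{main}
Let $a>0$, $0\leq\sigma<\frac12$, and let $u_1\in Z_\sigma$ be arbitrary. Equation \eqref{NLS} has a unique solution $u\in\mathcal C((0,\infty),Z_\sigma)\cap L^4_{loc}((0,\infty),L^\infty)$ with $u(1)=u_1$. Let $\chi$ be an associated solution of the binormal flow. There are a map $R:\R\to SO(3)$ and a constant $C$ such that the following holds for $0<t\leq1$. The sign $\pm$ is that of $x$.

\noindent(i) {\bf\em The selfsimilar structure on the whole line:} For all $x\in\R$ and $|x-x'|\leq1$,
$$|T(t,x)-R(x)T_a(t,x)|+|N(t,x)-R(x)N_a(t,x)|\leq C\omega(t),$$
$$|R(x)-R(x')|\leq C\omega(|x-x'|^2).$$
(ii) {\bf\em The trace at time 0:} Set $T_0(x)=R(x)A_a^\pm$ and $N_0(x)=R(x)B_a^\pm$. For $x\neq0$,
\begin{equation}\label{trace}
|T(t,x)-T_0(x)|+\left|N(t,x)e^{-ia^2\log\frac{\sqrt t}{|x|}}-N_0(x)\right|\leq C\omega(t)+C\frac{\sqrt t}{|x|}.
\end{equation}
There is a curve $\chi_0$ with tangent $T_0$ such that $\sup_x|\chi(t,x)-\chi_0(x)|\leq(2a+C\omega(t))\sqrt t$.

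\noindent(iii) {\bf\em The corner and the curvature:} We have $T_0(0^\pm)=R(0)A_a^\pm$, so $\chi_0$ has a corner of angle \eqref{angle}. On each side of the corner $T_0$ is locally absolutely continuous, and $T_0'/\ell\in L^2_\sigma$. If $\ell\,\hat u_1\in L^2$, then $T_0'\in L^2$.

\noindent(iv) {\bf\em Asymptotics in space:} For fixed $t$ the left side of \eqref{trace} tends to $0$ as $|x|\to\infty$. If $u_1'\in L^2$, then $T_0$ and $N_0$ have limits $T^{\pm\infty}$ and $N^{\pm\infty}$ at $\pm\infty$, and
$$|T(t,x)-T^{\pm\infty}|\leq \frac C{\sqrt{|x|}}+C\frac{\sqrt t}{|x|}.$$
\end{theorem}

The traces can be characterized completely. We call a solution of \eqref{BF} for $t>0$ \emph{admissible} if it is given by Theorem \ref{main} for some $a>0$ and $u_1\in Z_*$. By a \emph{curve with a corner} we mean a curve $\chi_0$, parametrized by arclength, whose tangent is locally absolutely continuous on $\R\setminus\{0\}$, whose curvature $|T_0'|$ is in $L^2_\sigma$ for some $\sigma<\frac12$, and for which $T_0(0^+)\neq\pm T_0(0^-)$. The two limits exist because $L^2_\sigma\subset L^1_{loc}$.

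\begin{theorem}\label{ivp}
The map $\chi\mapsto\chi_0$ is a bijection from the admissible solutions onto the curves with a corner. If $T_0'\in L^2_\sigma$, then $u_1\in Z_{\sigma'}$ for all $\sigma<\sigma'<\frac12$. Every admissible solution has a unique continuous extension to $t\in\R$ such that $\chi(-t,-x)$ is also admissible. This extension solves \eqref{BF} in the sense of distributions on $\R^2$.
\end{theorem}

For $u_1\in L^2$ the rate in \eqref{trace} is $t^{1/4}\log(e/t)$, and the exponent cannot be improved.

\begin{prop}\label{sharp}
For all $a>0$ and $\epsilon>0$ there is $u_1\in L^2$ such that, for all small $t$,
$$\sup_{1/2\leq x\leq1}|T(t,x)-T_0(x)|\geq t^{\frac14+\epsilon}.$$
\end{prop}

\begin{remark}
The data of \cite{BV3,BV4} satisfy the extra hypotheses in (iii) and (iv). Part (i) includes the region $|x|\lesssim\sqrt t$, which \cite{BV3} reaches only along sequences of times and without a rate. The range $\sigma<\frac12$ is the largest in this scale for which the notion of corner makes sense. Indeed, a plane curve whose tangent has argument $\log\log\frac1{|x|}$ near $0$ satisfies $\int_{|x|<1/4}|x||T_0'|^2<\infty$, and it has no one-sided tangents at $0$.
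\end{remark}

\begin{remark}
The constant $C$ depends on $a$, $\sigma$ and $u_1$. We do not prove that it is bounded on balls of $Z_\sigma$, and we do not decide whether the logarithm in $\omega$ is needed. As in \cite{BV4}, uniqueness holds among solutions obtained from Hasimoto's construction.
\end{remark}

Let us describe the proof. We write $u_1=\tilde u_1+w$, where $\tilde u_1$ is small and $w$ is a test function chosen so that it does not change the mass. The central point, Proposition \ref{comp}, is that the two corresponding solutions satisfy
$$\sup_t\|\psi(t)-\tilde\psi(t)\|_{L^\infty}<\infty.$$
Since $|\psi_a|=a/\sqrt t$, the large part of the perturbation is then negligible near $t=0$. To prove the bound we build a holomorphic matrix function of the spectral parameter that intertwines the two Lax pairs. On the real axis its evolution is by $SU(2)$ factors. Hence the size of its ``imaginary part'' is conserved, and the Hilbert transform recovers the rest.

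The Lax pair, the Jost solutions and the use of intertwining (dressing) matrices go back to Zakharov and Shabat \cite{ZS}. The parabolic cylinder solutions of \S\ref{sss} are classical, see \cite{DZ}. Hardy space estimates for the $SU(2)$ scattering transform appear in \cite{AMT,ALMTW}. Other ways of handling arbitrary discrete spectrum are in \cite{Zh,BM}; here we never need to locate the eigenvalues. The analysis of the linear part of \eqref{NLS} sharpens that of \cite{BV2,BV3}.

Section \ref{sframe} sets up the frame and the Lax pair. Section \ref{sscat} contains the scattering theory for decaying solutions of \eqref{NLS}, and Section \ref{slarge} shows that all solutions decay. Theorem \ref{main} is completed in Section \ref{slimit}. Theorem \ref{ivp} and Proposition \ref{sharp} are proved in Section \ref{sivp}. The Appendix treats the linear equation.

\section{The parallel frame and the Lax pair}\label{sframe}
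\subsection{Construction of the curve}
Matrices are measured in the operator norm, and $(\e_1,\e_2)$ is the canonical basis of $\C^2$. Set
$$J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad Q[f]=\frac12\begin{pmatrix}0&f\\-\overline f&0\end{pmatrix}.$$
For smooth $\psi$, equation \eqref{psi} is the compatibility condition of the system
\begin{equation}\label{lax}
\begin{aligned}
\Psi_x&=\left(-ikJ+Q[\psi]\right)\Psi,\\
\Psi_t&=\left(-2ik^2J+2kQ[\psi]+iJQ[\psi_x]+\frac i4\Big(|\psi|^2-\frac{a^2}t\Big)J\right)\Psi.
\end{aligned}
\end{equation}
For real $k$ the coefficients are in $su(2)$, and we take $\Psi\in SU(2)$.

We identify $X\in\R^3$ with $\left(\begin{smallmatrix}X_1&X_2+iX_3\\X_2-iX_3&-X_1\end{smallmatrix}\right)$. For $G\in SU(2)$ let $\cR(G)$ be the rotation $X\mapsto G^{-1}XG$. Take $k=0$ and let $(T,\Re N,\Im N)$ be the image of the canonical basis under $\cR(\Psi)$. Then
\begin{equation}\label{frame}
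T_x=\Re(\overline\psi N),\qquad N_x=-\psi T,\qquad T_t=\Im(\overline{\psi_x}N)=(T\land T_x)_x.
\end{equation}
This is the parallel frame of \cite[\S2]{BV3}. For rough $\psi$ we write \eqref{lax} at $k=0$ as
\begin{equation}\label{weak}
\Psi_x=Q[\psi]\Psi,\qquad \Psi_t=iJ(Q[\psi]\Psi)_x+\frac i4\Big(2|\psi|^2-\frac{a^2}t\Big)J\Psi.
\end{equation}

\begin{lemma}\label{rough}
Assume that on each compact time interval $\psi$ is a limit in $\mathcal C_tL^2_{loc}$ of smooth solutions of \eqref{psi}. Given $\Psi(1,0)\in SU(2)$, the system \eqref{weak} has a unique continuous distributional solution. It is the locally uniform limit of the solutions for the approximating sequence.
\end{lemma}
\begin{proof}
Let $Y_x=Q[\psi]Y$ with $Y(t,0)=I$. The function $Y$ is continuous and depends continuously on $\psi$, and every solution has the form $\Psi=Y\Psi(t,0)$. On a compact time interval choose a test function $\varphi\geq0$, with $\int\varphi=1$, supported where $|Y-I|\leq\frac12$. Then $\Psi(t,0)=(\int\varphi Y)^{-1}\int\varphi\Psi$. Testing the second equation with $\varphi$ gives the linear ODE
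$$\frac d{dt}\int\varphi\Psi=\left(\int iJ\Big(-\varphi'Q[\psi]+\frac\varphi4\Big(2|\psi|^2-\frac{a^2}t\Big)\Big)Y\right)\left(\int\varphi Y\right)^{-1}\int\varphi\Psi.$$
Its coefficient is continuous, and converges uniformly along the approximating sequence. This gives uniqueness and convergence, and we can pass to the limit in \eqref{weak}.
\end{proof}

The solutions in Theorem \ref{main} will satisfy this hypothesis, by continuous dependence on $u_1$. The identity $T_t=(T\land T_x)_x$ passes to the limit, and $|T\land T_x|=|\psi|\in L^4_{loc}L^\infty$. Hence there is a continuous $\chi$ with $\chi_x=T$ and $\chi_t=T\land T_x$. These are the solutions \emph{associated} with $u$.

\subsection{The selfsimilar solution}\label{sss}
Let $\nu=a^2/2$, and let $P$ be the solution of
\begin{equation}\label{P}
P'(z)=\frac a2\begin{pmatrix}0&e^{iz^2/4}\\-e^{-iz^2/4}&0\end{pmatrix}P(z),\qquad P(0)=I.
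\end{equation}
Put
$$\Theta=kx+2k^2t,\qquad z=\frac{x+4kt}{\sqrt t},\qquad\text{so that}\quad \frac{z^2}4=\frac{x^2}{4t}+2\Theta.$$
Differentiation shows that $\Psi_a=e^{-i\Theta J}P(z)$ solves \eqref{lax} with $\psi=\psi_a$. In particular $\cR(P(x/\sqrt t))$ gives the frame $(T_a,N_a)$.

\begin{lemma}\label{model}
There are $C_\pm\in SU(2)$ such that
\begin{equation}\label{Pasy}
P(z)=|z|^{-i\nu J}C_\pm+O(1/|z|),\qquad z\to\pm\infty.
\end{equation}
The matrix $M_a=\Psi_a\,(C_-^{-1}\e_1,\ C_+^{-1}\e_2)\,e^{i\Theta J}$ is entire in $k$, and its columns have norm at most $1$ for $\Im k\geq0$. Its determinant is $\alpha_a=e^{-\pi a^2/2}$. For fixed $(t,x)$, its off-diagonal entries at $k=i\kappa$ tend to $0$ as $\kappa\to+\infty$.
\end{lemma}
\begin{proof}
Consider the system
$$n_1'=\frac a2n_2,\qquad n_2'=\frac{iz}2n_2-\frac a2n_1.$$
It has the entire solution $n_1=c\,e^{\zeta^2/4}D_{-i\nu}(\zeta)$, $\zeta=-e^{i\pi/4}z/\sqrt2$, where $D_\mu$ is the parabolic cylinder function. We use two facts from \cite[\S12.8, \S12.9]{DLMF}: $(e^{\zeta^2/4}D_\mu)'=\mu e^{\zeta^2/4}D_{\mu-1}$, and $e^{\zeta^2/4}D_\mu(\zeta)=\zeta^\mu(1+O(\zeta^{-2}))$ for $|\arg\zeta|\leq\pi/2$. For a suitable $c$ they give
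\begin{equation}\label{nasy}
(n_1,n_2)=((-z)^{-i\nu},0)+O(1/|z|),\qquad \frac\pi4\leq\arg z\leq\pi.
\end{equation}
Along a horizontal line the derivative of $|n_1|^2+|n_2|^2$ is $-\Im z\,|n_2|^2$. So $|n_1|^2+|n_2|^2\leq1$ for $\Im z\geq0$, with equality on $\R$.

Let $n_j^\sharp(z)=\overline{n_j(-\overline z)}$. The columns $(n_1,e^{-iz^2/4}n_2)$ and $(e^{iz^2/4}n_2^\sharp,n_1^\sharp)$ solve the equation in \eqref{P} and are unit vectors on $\R$. Define $C_\mp$ by writing them as $PC_-^{-1}\e_1$ and $PC_+^{-1}\e_2$. A matrix of $SU(2)$ is determined by one column, so \eqref{nasy} gives \eqref{Pasy}. Moreover
$$M_a=\begin{pmatrix}n_1(z)&e^{ix^2/4t}n_2^\sharp(z)\\e^{-ix^2/4t}n_2(z)&n_1^\sharp(z)\end{pmatrix}.$$
The determinant is constant, and we compute it from \eqref{nasy} by letting $z\to i\infty$. The last assertion also follows from \eqref{nasy}.
\end{proof}
Comparing with \eqref{GRVest}, we see that $\cR(C_\pm)$ gives the frame $(A_a^\pm,B_a^\pm)$.

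\section{Scattering for decaying solutions}\label{sscat}
We fix $a$ and $\sigma$, and write $Z=Z_\sigma$.

\subsection{Linear estimates and local theory}
Let $U(\tau,s)$ be the real-linear propagator of $iu_\tau+u_{yy}+\frac{a^2}{2\tau}(u+\overline u)=0$, and put $f^*(\xi)=|\hat f(\xi)|+|\hat f(-\xi)|$. The next lemma is proved in the Appendix.

\begin{lemma}\label{linear}
For $\tau,s>0$ we have $|\widehat{U(\tau,s)f}|\leq C(1+|\log\frac\tau s|)f^*$. There is a real-linear bijection $\Lambda$ of $Z_*$ such that $|\widehat{\Lambda^{\pm1}f}|\leq C\ell f^*$ and, for $\tau\geq1$,
\begin{equation}\label{linscat}
\left|\tau^{-i\nu}e^{i\tau\xi^2}\widehat{U(\tau,1)f}(\xi)-\widehat{\Lambda f}(\xi)\right|\leq C\ell(\xi)\min\Big(1,\frac1{\tau\xi^2}\Big)f^*(\xi).
\end{equation}
\end{lemma}

By the Hausdorff--Young inequality, $Z\subset L^2+L^q$ for some $2\leq q<\infty$. We shall use the product estimate
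\begin{equation}\label{prod}
\|fg\|_Z\leq C\left(\|f\|_Z\|g\|_{L^\infty}+\|f\|_{L^\infty}\|g\|_Z\right).
\end{equation}
It is obvious for $\sigma=0$. For $\sigma>0$ and $f\in L^2+L^q$, Plancherel's theorem gives
$$\|f\|_Z^2\simeq\int_{|h|>1}\|f(\cdot+h)-f\|_{L^2}^2\,\frac{dh}{|h|^{1+2\sigma}},$$
since $L^2+L^q$ contains no nonzero polynomial. This implies \eqref{prod}.

For $\tau\geq1$ we have
$$\|\hat f\|_{L^1(|\xi|\leq\tau^{-1/2})}\leq C\tau^{-\delta}\|f\|_Z,\qquad \|\hat f\|_{L^2(|\xi|>\tau^{-1/2})}\leq\tau^{\frac14-\delta}\|f\|_Z.$$
Using the $L^4L^\infty$ Strichartz estimate for the high frequencies, we deduce
\begin{equation}\label{bern}
\sup_{y}\tau^{-\frac14}\|f\|_{L^2(y,y+\sqrt\tau)}+\left(\int_\tau^{2\tau}\|e^{is\partial_y^2}f\|_{L^\infty}^4\frac{ds}s\right)^{\frac14}\leq C\tau^{-\delta}\|f\|_Z.
\end{equation}
For $j\geq0$ let $I_j=[2^j,2^{j+1}]$ and
$$\|u\|_j=\sup_{I_j}\|u\|_Z+2^{j\delta}\left(\int_{I_j}\|u\|_{L^\infty}^4\frac{ds}s\right)^{\frac14}.$$
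Suppose that $iu_\tau+u_{yy}+\frac{a^2}{2\tau}(u+\overline u)=F$. We treat the potential as a source term in the free Duhamel formula, and \eqref{bern} gives
\begin{equation}\label{stri}
\|u\|_j\leq C\sup_{I_j}\|u\|_Z+C\int_{I_j}\|F\|_Z\,ds.
\end{equation}
If $\|u\|_j,\|v\|_j\leq\rho$, then by \eqref{prod} and H\"older's inequality
\begin{equation}\label{nonlin}
\int_{I_j}\|\cN(u)-\cN(v)\|_Z\frac{ds}s\leq C\left(2^{-j\delta}\rho+2^{-2j\delta}\rho^2\right)\|u-v\|_j.
\end{equation}

On a short time interval H\"older's inequality gains a power of the length. The usual contraction argument (see \cite{Ca}) therefore gives local well-posedness in $\mathcal C_\tau Z\cap L^4_\tau L^\infty$ from any positive time. The solution can be continued as long as $\|u\|_Z$ stays bounded, and it depends continuously on the datum on compact subintervals of its lifespan. If $X$ is one of the spaces $Z$, $L^2$, $Z\cap\dot H^1$, then
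\begin{equation}\label{tame}
\|\cN(u)\|_X\leq C\,b\,\|u\|_X,\qquad b=\|u\|_{L^\infty}+\|u\|_{L^\infty}^2.
\end{equation}
By Gronwall's lemma, $u$ stays in $X$, with bounded norm, on any bounded interval away from $\tau=0$ on which $b$ is integrable. The same standard argument in weighted Sobolev spaces shows that Schwartz data give solutions that are smooth in time with values in the Schwartz class. We call these \emph{Schwartz solutions}.

\subsection{Decay implies scattering}
We say that a solution on $[1,\infty)$ \emph{decays} if
\begin{equation}\label{decay}
\int_\tau^{2\tau}b(s)\frac{ds}s\leq C\tau^{-\delta}\log(e\tau),\qquad\tau\geq1.
\end{equation}
Define $f(\tau)=\tau^{-i\nu}e^{-i\tau\partial_y^2}u(\tau)$. Inserting the Fourier inversion formula in \eqref{pc} gives
\begin{equation}\label{h}
\phi(t)=t^{i\nu}e^{it\partial_x^2}h(t),\qquad h(t,x)=\frac{e^{i\pi/4}}{2\sqrt\pi}\,\overline{\hat f\Big(\frac1t,\frac x2\Big)}.
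\end{equation}

\begin{prop}\label{scat}
Let $u$ be a decaying solution with $u_1\in X$, where $X$ is as in \eqref{tame}. There is $u_\infty\in X$ such that for $\tau\geq1$
\begin{equation}\label{scatest}
\|u(\tau)\|_X\leq C\log(e\tau),\qquad\|u(\tau)-U(\tau,1)u_\infty\|_X\leq C\tau^{-\delta}\log^2(e\tau).
\end{equation}
Also $\|u\|_j\leq C(1+j)$. As $t\to0$, $h(t)$ converges in $L^2_{\sigma'}$, for each $\sigma<\sigma'<\frac12$, to
\begin{equation}\label{h0}
h_0(x)=\frac{e^{i\pi/4}}{2\sqrt\pi}\,\overline{\widehat{\Lambda u_\infty}\Big(\frac x2\Big)}.
\end{equation}
If $\ell\,\hat u_1\in L^2$, then the convergence holds in $L^2$.
\end{prop}
\begin{proof}
Duhamel's formula reads
\begin{equation}\label{duh}
u(\tau)=U(\tau,1)u_1+\int_1^\tau U(\tau,s)[i\cN(u(s))]\frac{ds}s.
\end{equation}
By Lemma \ref{linear} and \eqref{tame}, the function $p(\tau)=\|u(\tau)\|_X/\log(e\tau)$ satisfies
$$p(\tau)\leq C\|u_1\|_X+C\int_1^\tau b(s)\log(es)\,p(s)\frac{ds}s.$$
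So $p$ is bounded, by \eqref{decay} and Gronwall's lemma. Hence
$$u_\infty=u_1+\int_1^\infty U(1,s)[i\cN(u(s))]\frac{ds}s$$
converges in $X$, and
\begin{equation}\label{duhinf}
u(\tau)=U(\tau,1)u_\infty-\int_\tau^\infty U(\tau,s)[i\cN(u(s))]\frac{ds}s.
\end{equation}
Summing over dyadic intervals gives the second bound in \eqref{scatest}. The bound on $\|u\|_j$ follows from \eqref{stri}. The convergence of $h(t)$ follows from \eqref{scatest}, \eqref{linscat} and dominated convergence.

Finally let $\ell\,\hat u_1\in L^2$, so that we may take $X=L^2$. By interpolation,
$$\|\cN(u)\|_{L^{4/3}}\leq C\|u\|_{L^2}^{3/2}(b^{1/2}+b).$$
The right side, multiplied by $\log(es)$, is integrable for $ds/s$. By the Hausdorff--Young inequality, $\hat u_\infty-\hat u_1\in L^2\cap L^4$. Thus $\ell\,\hat u_\infty\in L^2$, and dominated convergence applies in $L^2$.
\end{proof}

\begin{prop}\label{small}
(a) For each $0<\tau_*\leq1$ there is $\epsilon_0\in(0,1]$ such that, if $\|u_1\|_Z\leq\epsilon_0$, then $u$ exists on $[\tau_*,\infty)$ and decays, and $\|u_\infty\|_Z\leq C\|u_1\|_Z$.

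\noindent(b) For each $u_\infty\in Z$ there is a solution of \eqref{duhinf} on some interval $[2^{j_0},\infty)$ with $\|u\|_j\leq C(1+j)$ for $j\geq j_0$. Two such solutions coincide for large times.
\end{prop}
\begin{proof}
We use the norm $\sup_j\|u\|_j/(1+j)$. By Lemma \ref{linear}, \eqref{stri} and \eqref{nonlin}, on a ball of radius $\rho$ the integral term in \eqref{duh} or \eqref{duhinf} has Lipschitz constant at most
$$C(\rho+\rho^2)\sum_{j\geq j_0}2^{-j\delta}(1+j)^4,$$
with $j_0=0$ for \eqref{duh}. In (a) we take $\rho=C\|u_1\|_Z$ small; the interval $[\tau_*,1]$ is covered by continuous dependence near the zero solution. In (b) we fix $\rho$ large and then take $j_0$ large.
\end{proof}

\section{Large perturbations}\label{slarge}
The aim of this section is to show that every solution is global and decays. The main step is the following comparison.

\begin{prop}\label{comp}
Let $w\in\mathcal C_c^\infty(\R)$. Let $\tilde u$ and $u$ be Schwartz solutions with data $\tilde u_1$ and $\tilde u_1+w$, where $\tilde u_1$ is as in Proposition \ref{small}(a) and
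\begin{equation}\label{mass}
\int\left(|a+\tilde u_1+w|^2-|a+\tilde u_1|^2\right)dy=0.
\end{equation}
There is a constant $K$, depending only on $a$, $\sigma$ and $w$, such that as long as both solutions exist
$$\|\psi(t)-\tilde\psi(t)\|_{L^\infty}\leq K,\qquad\text{that is,}\qquad\|u(\tau)-\tilde u(\tau)\|_{L^\infty}\leq\frac K{\sqrt\tau}.$$
\end{prop}

We shall often use two elementary facts about systems $Y'=WY$ with $W(x)\in su(2)$. The transfer matrices for $W_1$ and $W_2$ differ by at most $\|W_1-W_2\|_{L^1}$. Also, $|S_1S_2-I|\leq|S_1-I|+|S_2-I|$ for $S_1,S_2\in SU(2)$.

\subsection{A Plancherel inequality}
For $f\in L^1$ and $k\in\R$ let $S[f](k)$ be the transfer matrix from $-\infty$ to $+\infty$ of $Y'=Q[e^{2ikx}f]Y$. The first estimate below is a form of the classical trace formula; we include the short proof.

\begin{lemma}\label{planch}
If $f\in L^1\cap L^2$, then $\|S[f]-I\|_{L^2}\leq\|f\|_{L^2}$. If moreover $r\geq2$ and $0\leq\sigma'<\frac12-\frac1r$, then
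$$\|S[f]-I\|_{L^r}\leq C\left(\|f\|_{L^2_{\sigma'}}+\|f\|_{L^2_{\sigma'}}^{2/r}\right).$$
\end{lemma}
\begin{proof}
By Fatou's lemma it is enough to prove the first bound for $f\in\mathcal C_c^\infty$. Write the solution equal to $\e_1$ near $-\infty$ as $(y_1,e^{-2ikx}y_2)$. Then
$$y_1'=\tfrac12fy_2,\qquad y_2'=2iky_2-\tfrac12\overline fy_1.$$
For $\Im k\geq0$ the quantity $|y_1|^2+|y_2|^2$ is nonincreasing, so $S_{11}=y_1(+\infty)$ is holomorphic and bounded by $1$. At $k=i\kappa$, as $\kappa\to\infty$, we have $y_1\to1$ and $4\kappa y_2\to-\overline f$ uniformly. Hence $\kappa(1-S_{11}(i\kappa))\to\frac18\|f\|_{L^2}^2$. Poisson's formula and monotone convergence give $\int(1-\Re S_{11})dk=\frac\pi8\|f\|_{L^2}^2$. Since $|S-I|^2=2(1-\Re S_{11})$, the first bound follows.

For the second one, cut $f$ at the points $\pm2^{-j}$, $j\geq0$. A piece $f_j$ supported where $|x|\simeq2^{-j}$ satisfies
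$$\|S[f_j]-I\|_{L^r}\leq\|f_j\|_{L^2}^{2/r}\|f_j\|_{L^1}^{1-2/r}\leq C2^{-j(\frac12-\frac1r-\sigma')}\|f\|_{L^2_{\sigma'}}.$$
For the two unbounded pieces we interpolate with $|S-I|\leq2$. The matrix $S[f]$ is the product of the matrices of the pieces, so we can add these bounds.
\end{proof}

\subsection{Jost solutions}
Let $u$ be a Schwartz solution, so that $\phi(t)$ is a Schwartz function. Denote by $\mu_a^-,\mu_a^+$ the columns of $M_a$. For fixed $t$ and $\Im k\geq0$ define $M=(\mu^-,\mu^+)$ by
\begin{align*}
\mu^-(x)&=\mu_a^-(x)+\int_{-\infty}^xM_a(x)\diag(1,e^{2ik(x-x')})M_a(x')^{-1}Q[\phi(x')]\mu^-(x')\,dx',\\
\mu^+(x)&=\mu_a^+(x)-\int_x^\infty M_a(x)\diag(e^{2ik(x'-x)},1)M_a(x')^{-1}Q[\phi(x')]\mu^+(x')\,dx'.
\end{align*}
By Lemma \ref{model} the kernels of these Volterra equations are bounded by $C|\phi(x')|$. Hence $M$ is holomorphic for $\Im k>0$, and bounded and continuous for $\Im k\geq0$. The matrix $Me^{-i\Theta J}$ solves the first equation in \eqref{lax}. So $\alpha(k)=\det M$ does not depend on $x$.

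We claim that, for fixed $(t,x)$,
\begin{equation}\label{Minf}
M(i\kappa)-M_a(i\kappa)\to0,\qquad\kappa\to\infty.
\end{equation}
Replace $\mu^-$ by $\mu_a^-$ in the first integral. The first component of $M_a^{-1}Q[\phi]\mu_a^-$ is bounded by $C|\phi|$ times the off-diagonal entries of $M_a$, so it tends to $0$. The second component is multiplied by $e^{-2\kappa(x-x')}$. Thus this integral tends to $0$ pointwise and boundedly. Gronwall's lemma and dominated convergence give the claim for $\mu^-$, and $\mu^+$ is treated in the same way.

Now let $k$ be real, let $\Psi\in SU(2)$ solve both equations \eqref{lax}, and put $G=\Psi_a^{-1}\Psi$. Then
\begin{equation}\label{G}
\begin{aligned}
G_x&=\Psi_a^{-1}Q[\phi]\Psi_a\,G,\\
G_t&=\Psi_a^{-1}\Big(2kQ[\phi]+iJQ[\phi_x]+\frac i4(|\psi|^2-|\psi_a|^2)J\Big)\Psi_a\,G.
\end{aligned}
\end{equation}
The first equation shows that $G$ has limits $G_\pm$ as $x\to\pm\infty$. The second shows that they do not depend on $t$. Comparing the behaviour at $\mp\infty$, we obtain
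\begin{equation}\label{Mreal}
M=\Psi\,\left(G_-^{-1}C_-^{-1}\e_1,\ G_+^{-1}C_+^{-1}\e_2\right)e^{i\Theta J},\qquad k\in\R.
\end{equation}
In particular the columns of $M$ are unit vectors for real $k$, and $\alpha$ does not depend on $t$. With $\Gamma=G_+G_-^{-1}$ we have $\alpha=\det(\Gamma C_-^{-1}\e_1,C_+^{-1}\e_2)$, so
\begin{equation}\label{alpha}
|\alpha(k)|\leq1,\qquad|\alpha(k)-\alpha_a|\leq|\Gamma(k)-I|,\qquad k\in\R.
\end{equation}

\subsection{Two estimates on the real axis}
We work under the hypotheses of Proposition \ref{comp}, and mark with a tilde the objects attached to $\tilde u$. Fix $\sigma'>\sigma$ and an integer $p$ such that $\sigma'<\frac12-\frac1{2p}$.

\begin{lemma}\label{tail}
We have $\|\tilde\alpha-\alpha_a\|_{L^{2p}(\R)}\leq C(a,\sigma)$.
\end{lemma}
\begin{proof}
Since $\tilde\Gamma$ is conserved, we may compute it as $t\to0$. Put
$$g_t=|x/\sqrt t|^{ia^2}\tilde\phi(t)=|x|^{ia^2}e^{it\partial_x^2}\tilde h(t).$$
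The datum $\tilde u_1$ is a Schwartz function, so Proposition \ref{scat} shows that $g_t\to|x|^{ia^2}\tilde h_0$ in $L^2$. By Proposition \ref{small}(a) and Lemma \ref{linear}, $\|\tilde h_0\|_{L^2_{\sigma'}}\leq C(a,\sigma)$.

Fix $k\in\R$. For $t\leq1$ and $\pm x>0$, \eqref{Pasy} gives
$$\left|P(z)-|x/\sqrt t|^{-i\nu J}C_\pm\right|\leq C_k\min(1,\sqrt t/|x|).$$
Therefore the coefficient $\Psi_a^{-1}Q[\tilde\phi]\Psi_a$ in \eqref{G} equals $C_\pm^{-1}Q[e^{2i\Theta}g_t]C_\pm$, up to an error whose $L^1$ norm is at most $C_kt^{1/4}\|g_t\|_{L^2}$. This error tends to $0$. The constant phase $e^{4ik^2t}$ only conjugates the transfer matrix. Thus
$$|\tilde\Gamma(k)-I|\leq\liminf_{t\to0}\Big(|S[g_t\mathbf 1_{x>0}](k)-I|+|S[g_t\mathbf 1_{x<0}](k)-I|\Big).$$
We conclude by Fatou's lemma, Lemma \ref{planch} with $r=2p$, and \eqref{alpha}.
\end{proof}

Let $w$ be supported in $(-L,L)$. Let $Y(x_2,x_1)$ be the transfer matrix from $x_1$ to $x_2$ of the first equation in \eqref{lax} at $t=1$, and set
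$$d(k)=|Y(L,-L)-\tilde Y(L,-L)|\leq2,\qquad k\in\R.$$

\begin{lemma}\label{bump}
We have $\|d\|_{L^1(\R)}\leq C(a,\sigma,w)$.
\end{lemma}
\begin{proof}
Write $Q=Q[\psi(1)]$, $\tilde Q=Q[\tilde\psi(1)]$ and $D=Q-\tilde Q=Q[e^{ix^2/4}\overline w]$. Then
$$Y(L,-L)-\tilde Y(L,-L)=\int Y(L,x)D(x)\tilde Y(x,-L)\,dx.$$
Since $J$ anticommutes with off-diagonal matrices,
$$\partial_x\big(Y(L,x)JD\,\tilde Y(x,-L)\big)=Y(L,x)\big(2ikD+JD'+J(QD+D\tilde Q)\big)\tilde Y(x,-L).$$
Moreover $QD+D\tilde Q=Q^2-\tilde Q^2=-\varrho I$, where $\varrho=\frac14(|\psi(1)|^2-|\tilde\psi(1)|^2)$. Hence
\begin{equation}\label{ibp}
2ik\big(Y(L,-L)-\tilde Y(L,-L)\big)=-\int Y(L,x)J(D'-\varrho I)\tilde Y(x,-L)\,dx.
\end{equation}
The norms of $\psi(1)$ and $\tilde\psi(1)$ in $L^2(-L,L)$ are bounded by $C(a,\sigma,w)$. By Lemma \ref{planch}, so are the $L^2(dk)$ norms of $Y(x_2,x_1)-e^{-ik(x_2-x_1)J}$ and of its analogue for $\tilde Y$, for $-L\leq x_1\leq x_2\leq L$. By Minkowski's inequality we can replace both transfer matrices on the right of \eqref{ibp} by the free ones, with an error bounded in $L^2(dk)$.

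After this replacement, the term with $D'$ is a Fourier transform of a fixed test function, up to unimodular factors. The term with $\varrho$ is $Je^{-2ikLJ}\int\varrho$, which vanishes by \eqref{mass}. So $k\,d(k)$ is bounded in $L^2$, and the Cauchy--Schwarz inequality ends the proof.
\end{proof}

\subsection{Proof of Proposition \ref{comp}}
The function $\tilde\alpha$ may have zeros, so we cannot use $M\tilde M^{-1}$. Instead we set
$$\beta=1-\Big(1-\frac{\tilde\alpha}{\alpha_a}\Big)^p,\qquad F=\frac\beta{\tilde\alpha}\,M\adj(\tilde M),\qquad E=F-I,$$
where $\adj$ is the adjugate matrix. The factor $\beta/\tilde\alpha$ is a polynomial in $\tilde\alpha$. Hence, for each $(t,x)$, $F$ is holomorphic and bounded in the upper half plane, and continuous up to the boundary. By \eqref{Minf}, $\tilde\alpha(i\kappa)\to\alpha_a$ and $E(i\kappa)\to0$ as $\kappa\to\infty$. Furthermore
\begin{equation}\label{Fx}
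F_x=-ik[J,F]+Q[\psi]F-FQ[\tilde\psi].
\end{equation}
In the three steps below the constants depend only on $a$, $\sigma$ and $w$.

\smallskip\noindent{\it Step 1: the boundary values.}
Let $k\in\R$ and $t=1$. At $x=-L$ we have $\mu^-=\tilde\mu^-$, and at $x=L$ we have $\mu^+=\tilde\mu^+$. So $|M-\tilde M|\leq d(k)$ at $x=-L$, and $F(1,-L,k)=\beta(k)I+O(d(k))$. By \eqref{Mreal}, $F=\Psi F_0(k)\tilde\Psi^{-1}$ with $F_0$ independent of $(t,x)$. Therefore, for all $(t,x)$,
\begin{equation}\label{Freal}
F(t,x,k)=\beta(k)V(t,x,k)+O(d(k)),\qquad V\in SU(2).
\end{equation}
In particular $F^*F=|\beta|^2I+O(d)$, and Lemma \ref{bump} gives
\begin{equation}\label{L1}
\|(F^*F)_{12}\|_{L^1(dk)}\leq C.
\end{equation}

\smallskip\noindent{\it Step 2: an $L^2$ bound.}
Choose a basis of the complex $2\times2$ matrices consisting of $I$ and a real basis of $su(2)$. The elements of $SU(2)$ have real coordinates in it. Let $E_j$ be a coordinate of $E$. By \eqref{Freal}, on the real axis
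$$|\Im E_j|\leq C\left(|\Im\beta|+d\right)\leq C\left(|\tilde\alpha-\alpha_a|^p+d\right).$$
So $\|\Im E_j\|_{L^2(dk)}\leq C$ by Lemmas \ref{tail} and \ref{bump}. The bounded harmonic function $\Im E_j$ is the Poisson integral of its boundary values. Hence $E_j$ differs by a real constant from the function of the Hardy space $H^2$ that has the same imaginary part. This constant is zero because $E_j(i\kappa)\to0$. Since the Hilbert transform is an isometry of $L^2$, we obtain for all $(t,x)$
\begin{equation}\label{L2}
\|E\|_{L^2(dk)}\leq C,\qquad|E(i\kappa)|\leq C\kappa^{-1/2}.
\end{equation}

\smallskip\noindent{\it Step 3: recovery of the potential.}
Take $k=i\kappa$ in \eqref{Fx} and let $\kappa\to\infty$. By \eqref{L2}, $\kappa[J,E(i\kappa)]\to-Q[\psi-\tilde\psi]$ in the sense of distributions in $x$. Adding the entry $12$ to minus the conjugate of the entry $21$ gives
$$\kappa\,(E+E^*)_{12}(i\kappa)\longrightarrow-\frac12(\psi-\tilde\psi).$$
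On the other hand, $(E+E^*)_{12}$ is bounded and harmonic, and it equals $(F^*F)_{12}-(E^*E)_{12}$. Poisson's formula, \eqref{L1} and \eqref{L2} give
$$\left|\kappa\,(E+E^*)_{12}(i\kappa)\right|\leq\frac1\pi\int\frac{\kappa^2}{\kappa^2+k^2}\left(|(F^*F)_{12}|+|E|^2\right)dk\leq C.$$
This bound is uniform in $\kappa$, $t$ and $x$, and the Proposition follows.\qed

\subsection{Global existence and decay}
\begin{prop}\label{global}
For every $u_1\in Z$ the solution of \eqref{NLS} exists on $(0,\infty)$ and decays.
\end{prop}
\begin{proof}
Fix $0<\tau_*\leq1$ and let $\epsilon_0$ be given by Proposition \ref{small}(a). We first find $w\in\mathcal C_c^\infty$ such that $\tilde u_1=u_1-w$ satisfies \eqref{mass} and $\|\tilde u_1\|_Z<\epsilon_0$. Condition \eqref{mass} reads
$$\mathcal M(w):=\int\left(2\Re(\overline w(a+u_1))-|w|^2\right)=0.$$
Take $w_0\in\mathcal C_c^\infty$ with $\|u_1-w_0\|_Z<\epsilon_0/2$. Take a real test function $\varphi$ with integral $1$, and put $\varphi_n=n^{-1}\varphi(\cdot/n)$. Then $\varphi_n\to0$ in $L^r$ for all $r>1$, and in particular in $Z$. Since $u_1\in L^2+L^q$,
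$$\mathcal M(w_0+\lambda\varphi_n)=\mathcal M(w_0)+2a\lambda+o(1),$$
uniformly for $\lambda$ in bounded subsets of $\R$. For large $n$ the intermediate value theorem gives a suitable $w=w_0+\lambda\varphi_n$.

Next we approximate $\tilde u_1$ in $Z$ by Schwartz functions. Adding to them real multiples of $w$ that tend to zero, we can preserve \eqref{mass}. Proposition \ref{comp} applies to these approximations with a fixed constant $K$. By continuous dependence,
$$\|u(\tau)\|_{L^\infty}\leq\|\tilde u(\tau)\|_{L^\infty}+K\tau^{-1/2}$$
on the part of the lifespan of $u$ that lies in $[\tau_*,\infty)$. Thus $b$ is integrable on bounded subintervals, and by \eqref{tame} the solution exists on $[\tau_*,\infty)$. It decays because $\tilde u$ does and $\delta<\frac12$. Since $\tau_*$ is arbitrary, the proof is complete.
\end{proof}

Equation \eqref{NLS} is invariant under $u\mapsto u(\lambda^2\tau,\lambda y)$, and dilations preserve $Z$. So the solution is also global when the datum is given at any other positive time. Together with Propositions \ref{scat} and \ref{small}(b), this shows that
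\begin{equation}\label{bij}
u_1\mapsto u_\infty\ \text{ is a bijection of }Z_\sigma\text{ for each }0\leq\sigma<\tfrac12.
\end{equation}

\section{The limit of the frame as $t$ goes to 0}\label{slimit}
We now prove (i)--(iv) of Theorem \ref{main}. In this section $k=0$, $P$ stands for $P(x/\sqrt t)$, and $G=P^{-1}\Psi$, where $\Psi$ is given by Lemma \ref{rough}.

\subsection{Uniform convergence}
For $0<t\leq1$ define
$$\eta(t,x)=t^{1/4}\sup_{t/2\leq t'\leq t}\|\phi(t')\|_{L^2(x-\sqrt t,\,x+\sqrt t)}.$$
By \eqref{pc}, \eqref{bern} and \eqref{scatest},
\begin{equation}\label{eta}
\eta(t,x)\leq Ct^\delta\sup_{1/t\leq\tau\leq2/t}\|u(\tau)\|_Z\leq C\omega(t).
\end{equation}

\begin{lemma}\label{osc}
The oscillation of $G$ on the box $[t/2,t]\times[x-\sqrt t,x+\sqrt t]$ is at most $C(\eta+\eta^2)$, where $\eta=\eta(t,x)$ and $C$ depends only on $a$.
\end{lemma}
\begin{proof}
By Lemma \ref{rough} we may assume that $\psi$ is smooth. Since $|G_x|=|\phi|/2$, the oscillation in space at a fixed time is at most $C\eta$. Let $\varphi\geq0$ be supported in $[x-\sqrt t,x+\sqrt t]$, with $\int\varphi=1$, $\varphi\leq Ct^{-1/2}$ and $|\varphi'|\leq Ct^{-1}$. We test the second equation in \eqref{G} with $\varphi$ and integrate by parts the term with $\phi_x$. As $|P_x|=|\psi_a|/2$ and $|\Psi_x|=|\psi|/2$, we get on $[t/2,t]$
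$$\left|\partial_t\int\varphi G\right|\leq C\int\left(|\varphi'||\phi|+\varphi|\psi_a||\phi|+\varphi|\phi|^2\right)\leq\frac Ct(\eta+\eta^2).$$
It remains to integrate in time.
\end{proof}

We apply the Lemma at the times $2^{-j}t$ and sum in $j$. By \eqref{eta} there is a continuous $G_0:\R\to SU(2)$ such that
\begin{equation}\label{G0}
|G(t,x)-G_0(x)|\leq C\sum_{j\geq0}\eta(2^{-j}t,x)\leq C\omega(t).
\end{equation}
Taking $t=|x-x'|^2$ gives $|G_0(x)-G_0(x')|\leq C\omega(|x-x'|^2)$. Since $\cR(PG)=\cR(G)\cR(P)$, part (i) holds with $R=\cR(G_0)$.

Estimate \eqref{trace} follows from (i) and \eqref{GRVest}. Moreover $|\chi_t|=|\psi|\leq a/\sqrt t+|\phi|$, and by \eqref{decay}
$$\int_0^t\|\phi(t')\|_{L^\infty}dt'=\int_{1/t}^\infty\|u(\tau)\|_{L^\infty}\frac{d\tau}{\tau^{3/2}}\leq C\sqrt t\,\omega(t).$$
So $\chi(t)$ converges uniformly, at the stated rate, to a curve whose tangent is $T_0$. This proves (ii). The value of $T_0(0^\pm)$ in (iii) follows from the continuity of $R$.

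\subsection{The curvature at time 0}
\begin{lemma}\label{curv}
Let $g=|x|^{ia^2}h_0$, with $h_0$ as in \eqref{h0}. On each side of $0$,
\begin{equation}\label{frame0}
T_0'=\Re(\overline gN_0),\qquad N_0'=-gT_0.
\end{equation}
\end{lemma}
\begin{proof}
The frame $(T_0,N_0)$ is given by $\cR(C_\pm G_0)$. So we have to show that $G_0'=C_\pm^{-1}Q[g]C_\pm G_0$ for $\pm x>0$. Let $\varphi$ be a test function supported in this half line. By \eqref{G},
\begin{equation}\label{test}
-\int\varphi'G=\int\varphi\,P^{-1}Q[\phi]PG.
\end{equation}
Let $\rho>0$ be less than half the distance from $0$ to the support of $\varphi$. In \eqref{h} we split $h(t)$ into its parts on $|x|>\rho$ and on $|x|\leq\rho$, and we write accordingly $\phi=\phi^>+\phi^<$.

By Proposition \ref{scat}, $t^{-i\nu}\phi^>\to h_0\mathbf 1_{|x|>\rho}$ in $L^2$. By \eqref{Pasy} and \eqref{G0}, the contribution of $\phi^>$ to \eqref{test} tends to $\int\varphi\,C_\pm^{-1}Q[g]C_\pm G_0$.

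For the other part we use
$$\phi^<(t,x)=\frac{t^{i\nu}}{\sqrt{4\pi it}}\int_{|x'|\leq\rho}e^{i\frac{(x-x')^2}{4t}}h(t,x')\,dx'.$$
The phase is not stationary for $x$ in the support of $\varphi$, and one integration by parts in $x$ gains a factor $t$. On this support, $P_x$ and $\Psi_x$ have $L^1$ norm $O(t^{-1/2})$, by \eqref{eta}. So for small $t$ the contribution of $\phi^<$ is at most
$$C_\varphi\|h(t)\|_{L^1(|x|\leq\rho)}\leq C_\varphi\,\rho^{\frac12-\sigma'},$$
where $\sigma<\sigma'<\frac12$ and $C_\varphi$ does not depend on $\rho$. We let $t\to0$ and then $\rho\to0$.
\end{proof}

Thus $|T_0'|=|h_0|$. The remaining assertions of (iii) follow from Lemma \ref{linear} and Proposition \ref{scat}.

\subsection{Asymptotics in space}
The image under $u$ of a compact time interval is compact in $Z\subset L^2+L^q$. Hence $\eta(t,x)\to0$ as $|x|\to\infty$, for each $t$. By dominated convergence in \eqref{G0}, $G(t,x)-G_0(x)\to0$. With \eqref{GRVest} this gives the first assertion of (iv).

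Assume now that $u_1'\in L^2$, and apply Proposition \ref{scat} with $X=Z\cap\dot H^1$. By Lemma \ref{linear}, $xg\in L^2$, so $g\in L^1$. By \eqref{frame0}, $T_0$ and $N_0$ have limits at $\pm\infty$. Also, by \eqref{linscat} and \eqref{scatest}, $u(\tau)$ is bounded in $Z_{\sigma'}\cap\dot H^1\subset L^\infty$ for $\tau\geq1$.

We end with the integration by parts of \cite[Lemma 3.1]{BV3}. For $0<x<x'$,
$$T(t,x')-T(t,x)=\Re\int_x^{x'}\frac{2i\sqrt t}s\,\partial_s\big(e^{-i\frac{s^2}{4t}}\big)\,(a+u)\Big(\frac1t,\frac st\Big)N(t,s)\,ds.$$
When the derivative falls on $N$ we obtain a purely imaginary term, since $N_s=-\psi T$. When it falls on $u$, the Cauchy--Schwarz inequality gives the bound $C\|u_y(1/t)\|_{L^2}x^{-1/2}$. The other terms are $O(\sqrt t/x)$. We let $x'\to\infty$, and argue in the same way for $x<0$. Theorem \ref{main} is proved.

\section{Curves with a corner}\label{sivp}
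\subsection{Proof of Theorem \ref{ivp}}
By Theorem \ref{main}(iii), the trace of an admissible solution is a curve with a corner. Conversely, let $\chi_0$ be such a curve, with $T_0'\in L^2_\sigma$. Its angle determines $a>0$ by \eqref{angle}. Since $A_a^+$ and $A_a^-$ are not collinear, there is a unique rotation $R_0$ with $R_0A_a^\pm=T_0(0^\pm)$. On each side of $0$ we solve the linear equation
$$N_0'=-(T_0'\cdot N_0)\,T_0,\qquad N_0(0^\pm)=R_0B_a^\pm,$$
and we set $g=T_0'\cdot N_0$. The frame $(T_0,N_0)$ stays orthonormal and satisfies \eqref{frame0}. In particular $|g|=|T_0'|\in L^2_\sigma$.

Formula \eqref{h0} with $h_0=|x|^{-ia^2}g$ determines a unique $u_\infty\in Z_*$. By Lemma \ref{linear} it belongs to $Z_{\sigma'}$ for all $\sigma<\sigma'<\frac12$. By \eqref{bij} it comes from a unique $u_1\in Z_*$, which belongs to the same spaces. Among the associated solutions choose the one with $R(0)=R_0$ and $\chi(0,0)=\chi_0(0)$. By Lemma \ref{curv}, its frame at time $0$ solves the same linear system as $(T_0,N_0)$, with the same values at $0^\pm$. So its trace is $\chi_0$.

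For any admissible solution with trace $\chi_0$, Theorem \ref{main}(iii) and Lemma \ref{curv} force successively the same $a$, $R(0)$, $N_0$, $g$ and $u_\infty$. Hence they force the same $u_1$ and the same $\chi$. This proves the bijection.

Finally, \eqref{BF} is invariant under $(t,x)\mapsto(-t,-x)$, and $\chi_0(-x)$ is again a curve with a corner. The admissible solution with this trace gives the unique extension. It is continuous across $t=0$, and $|\chi_{xx}|=|\psi|$ is locally integrable up to $t=0$ from both sides. So \eqref{BF} holds in the sense of distributions on $\R^2$.\qed

\subsection{Proof of Proposition \ref{sharp}}
We may assume $\epsilon<\frac14$. Let $h_0=\varphi_0(x)(x-1)_+^{\epsilon-1/2}$, where $\varphi_0\in\mathcal C_c^\infty((0,2))$ equals $1$ near $1$. The corresponding $u_\infty$ is in $L^2$, and its Fourier transform is supported in $\frac12\leq|\xi|\leq1$. By \eqref{bij} it comes from some $u_1\in L^2$. We take $\sigma=0$. By \eqref{linscat} and \eqref{scatest},
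\begin{equation}\label{hrate}
\|h(t)-h_0\|_{L^2}\leq Ct^{1/4}\log^2(e/t).
\end{equation}

Let $\varphi\in\mathcal C_c^\infty((-\infty,0))$ be real and put $\varphi_t(x)=\varphi((x-1)/\sqrt t)$. By Lemma \ref{curv}, $T_0$ is constant on $(0,1]$. So for small $t$
$$C\sup_{1/2\leq x\leq1}|T(t,x)-T_0(x)|\geq\left|\int\varphi_tT_x\right|=\left|\Re\int\varphi_t\,(\overline{\psi_a}+\overline\phi)N\right|.$$
We have $\int|\varphi_t\phi|\leq C\omega(t)$ by \eqref{eta}. The term with $\psi_a$ is $O(\sqrt t)$, as we see by writing $\overline{\psi_a}=\frac{2it}x\partial_x\overline{\psi_a}$ and integrating by parts. On the support of $\varphi_t$ we have $N(t,x)=N(t,1)+O(\omega(t))$, by Theorem \ref{main}(i)--(ii). Also $|\Re(\overline\lambda N)|=|\lambda|$ for $\lambda\in\C$. Using \eqref{h} and \eqref{hrate} we find
$$\left|\int\varphi_tT_x\right|=\left|\int\varphi_t\,e^{it\partial_x^2}h_0\right|+O\big(\sqrt t\log^2t\big)=t^{\frac14+\frac\epsilon2}(|c|+o(1)),$$
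where, by scaling, $c=\langle e^{i\partial_y^2}y_+^{\epsilon-1/2},\varphi\rangle$.

Up to a dilation and a smooth nonvanishing factor, $e^{i\partial_y^2}y_+^{\epsilon-1/2}$ is the Fourier transform of a nonzero tempered distribution supported in a half line. It is therefore the boundary value of a nonzero holomorphic function, and cannot vanish on an interval. So we can choose $\varphi$ with $c\neq0$.\qed

\section{Appendix: the linear evolution}
We prove Lemma \ref{linear}. Fix $\xi\neq0$ and use the variable $r=\tau\xi^2$. For a solution $u$ of the linear equation, the vector $X=(\widehat{\Re u},\widehat{\Im u})(\xi)$ satisfies
$$X_1'=X_2,\qquad X_2'=\Big(-1+\frac{a^2}r\Big)X_1.$$

Let $0<r_0\leq1$. For $0<r\leq r_0$ write $X=L\tilde X$, with
$$L(r)=\begin{pmatrix}1&0\\a^2\log(r/r_0)&1\end{pmatrix}.\qquad\text{Then}\qquad\tilde X'=L^{-1}\begin{pmatrix}0&1\\-1&0\end{pmatrix}L\,\tilde X.$$
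The coefficient is $O(1+\log^2(r/r_0))$, and its integral over $(0,r_0)$ is bounded uniformly in $r_0$. Hence the propagator of $X$ between $r$ and $r_0$, in either direction, has norm at most $C(1+\log(r_0/r))$.

For $r\geq1$ put $\vartheta=r-\nu\log r$ and $\zeta_\pm=e^{\pm i\vartheta}(X_1\pm iX_2)$. Then
$$\zeta_\pm'=\pm\frac{i\nu}re^{\pm2i\vartheta}\zeta_\mp.$$
By one integration by parts, this system can be written as $\zeta'=B'\zeta$ with $|B|+|B'|\leq C/r$. So
$$((I-B)\zeta)'=-BB'\zeta=O(r^{-2})|\zeta|.$$
It follows that $\zeta(\infty)$ exists, that the linear map $\zeta(r)\mapsto\zeta(\infty)$ and its inverse are bounded uniformly for $r\geq1$, and that $|\zeta(r)-\zeta(\infty)|\leq C|\zeta(\infty)|/r$.

Altogether, the propagator between any two values $r$ and $r'$ has norm at most
$$C\left(1+\left|\log\frac{m(r)}{m(r')}\right|\right)\leq C\left(1+\left|\log\frac r{r'}\right|\right).$$
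This is the first assertion. For $u(\tau)=U(\tau,1)f$ we have $\tau^{-i\nu}e^{i\tau\xi^2}\hat u(\tau,\xi)=|\xi|^{ia^2}\zeta_+(\tau\xi^2)$, and we define
$$\widehat{\Lambda f}(\xi)=|\xi|^{ia^2}\zeta_+(\infty).$$
Then the conjugate of $\widehat{\Lambda f}(-\xi)$ is $|\xi|^{-ia^2}\zeta_-(\infty)$. So $\Lambda$ acts on the pair $(\hat f(\xi),\overline{\hat f(-\xi)})$ by an invertible matrix. This matrix and its inverse are $O(\ell(\xi))$, because the evolution starts at $r=\xi^2$. Estimate \eqref{linscat} follows from the rate of convergence of $\zeta$ when $\tau\xi^2\geq1$, and from the bound on the propagator when $\tau\xi^2\leq1$. Finally, multiplication by $\ell$ maps $L^2_\sigma$ into $L^2_{\sigma'}$ for $\sigma'>\sigma$, so $\Lambda$ is a bijection of $Z_*$.\qed

\end{document}
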